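\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\fib}{fib}
\newcommand{\cc}{\mathcal}
\newcommand{\bb}{\mathbb}
\newcommand{\St}{\mathsf{St}}
\newcommand{\RR}{\mathbf R}
\newcommand{\Og}{\Omega_{\bb G}}
\newcommand{\et}{\textrm{\rm \'et}}
\newcommand{\nis}{\mathrm{nis}}
\newcommand{\git}{/\!/}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defs}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{A motivic spectral sequence for group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A motivic spectral sequence is constructed for the equivariant $K$-theory of smooth varieties acted on by an arbitrary linear algebraic group in characteristic zero. It converges strongly to the $K$-groups themselves, with no completion. Its $E_2$-term is a homotopy invariant motivic cohomology with coefficients in the representation rings of the stabilizers. The main theorem identifies the equivariant Grayson tower with a slice tower. With finite coefficients and in high weights, the $E_2$-term is computed as \'etale cohomology of the quotient variety.
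\end{abstract}

\maketitle

\section{Introduction}

For a compact Lie group $G$ acting on a compact space $X$, Segal~\cite{Seg} constructed a spectral sequence
$$E_2^{pq}=H^p(X/G,\cc K^q)\Longrightarrow K_G^{p+q}(X).$$
The sheaf $\cc K^q$ is zero for odd $q$. For even $q$ its stalk at an orbit is the representation ring of the stabilizer. If $G$ is trivial this is the Atiyah--Hirzebruch spectral sequence, whose algebraic counterpart, the motivic spectral sequence, is well understood~\cite{Gr,Sus,Lev,GP}. The problem of finding a counterpart of Segal's spectral sequence for Thomason's groups $K_*^G(X)$~\cite{Th} has had three partial answers:

\begin{itemize}
\item[(ESS1)] for finite groups, the spectral sequence of Levine and Serp\'e~\cite{LS}, which is a Borel--Moore theory built from a coniveau filtration;
\item[(ESS2)] for arbitrary groups, the Borel construction~\cite{EG,Kr}, which only sees the completion of $K_*^G(X)$ at the augmentation ideal;
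\item[(ESS3)] the Kahn--Levine spectral sequence for central simple algebras~\cite{KL}, which covers gerbes over a field.
\end{itemize}

Bredon motivic cohomology for finite groups is developed in~\cite{HVO}. As far as we know, the problem has remained open for groups of positive dimension.

In this paper we solve it for all linear algebraic groups in characteristic zero. For a smooth quasi-projective variety $X$ with a linearized $G$-action we obtain a strongly convergent spectral sequence
$$E_2^{pq}=H^{p-q}([X/G],\RR(-q))\Longrightarrow K^G_{-p-q}(X)$$
(see Theorem~\ref{main}). It is multiplicative, contravariant for all morphisms of quotient stacks, and invariant under all equivariant affine bundles. The complexes $\RR(n)$ come from Grothendieck groups of equivariant vector bundles with $n$ commuting automorphisms. They satisfy Mayer--Vietoris and cancellation, and they specialize to motivic cohomology on schemes and to (ESS3) on gerbes. If $X$ is affine, $G$ is reductive and the ground field is algebraically closed, then for $n\geq\dim X\git G$
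$$H^p([X/G],\RR(n)/m)\cong H^p_{\et}(X\git G,\cc R\otimes\mu_m^{\otimes n}),$$
where $\cc R$ is the sheaf of representation rings of stabilizers (see Theorem~\ref{etale}). The right hand side is the analogue of Segal's $E_2$-term.

The idea is taken from Garkusha and Panin~\cite{GP}. They recognize Grayson's tower as the slice tower by showing that its $n$th stage is $n$-effective and that its $n$th layer is orthogonal to $(n+1)$-effective spectra. These two properties determine a tower together with its maps. We establish them on the site of smooth quotient stacks (see Theorem~\ref{towers}).

Grayson's construction applies to equivariant bundles on an affine variety without change, but by itself it says nothing about the layers. Two further results are needed. First, both properties can be tested on gerbes over fields (Theorem~\ref{detect}). This follows from Luna's slice theorem, and extends to reductive groups the isotropy separation arguments known for finite groups~\cite{GH,Ba}. Second, we need a version of Suslin's theorem~\cite{Sus} for division algebras (Theorem~\ref{algebra}).

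The complexes $\RR(n)$ are defined by motivic localization. We do not claim that Nisnevich sheafification alone suffices, and we do not treat singular varieties or positive characteristic.

The ground field $k$ has characteristic zero, and reductive groups may be disconnected. We write $AffSm/Y$ for the category of affine schemes that are smooth and of finite type over $Y$. Presheaves of spectra are treated $\infty$-categorically. They are extended to essentially smooth schemes by continuity.

\section{Preliminaries}

This section fixes notation and states the results that we quote.

\subsection{Affine quotient stacks}

Let $\St$ be the 2-category of $k$-stacks of the form $\cc X=[X/G]$, where $X$ is smooth and affine and $G$ is reductive. It is closed under products. The scheme
$$Y_{\cc X}:=\spec\Gamma(\cc X,\cc O)=X\git G$$
is of finite type, and every morphism from $\cc X$ to an affine scheme factors uniquely through it. For $U\to Y_{\cc X}$ put $\cc X_U=\cc X\times_{Y_{\cc X}}U$. If $U\in AffSm/Y_{\cc X}$, then $\cc X_U\in\St$ and $Y_{\cc X_U}=U$.

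The functor of global sections is exact on quasi-coherent sheaves on $\cc X$. Hence exact sequences of vector bundles split and torsors under vector bundles have sections. Also, disjoint closed substacks have disjoint closed images in $Y_{\cc X}$.

We use two theorems of Luna~\cite{Lu}, valid over an algebraic closure of $k$.

\begin{itemize}
\item[(L1)] \'Etale locally on $Y_{\cc X}$, the map $\cc X\to Y_{\cc X}$ is a base change of $[V/H]\to V\git H$ along an \'etale map. Here $H$ is the stabilizer of a closed orbit, which is reductive, and $V$ is a representation of $H$.
\item[(L2)] Let $\phi:X'\to X$ be a $G$-map of smooth affine varieties. Suppose $\phi$ is \'etale along a closed orbit $O$ and maps it isomorphically onto a closed orbit. Then over a neighbourhood of the image of $O$ in $X'\git G$, the map $X'\git G\to X\git G$ is \'etale and $\phi$ is its base change.
\end{itemize}

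\subsection{Grayson's tower}

Given an additive category $\cc A$, let $\cc A(\bb G_m^{\times n})$ be the category of objects of $\cc A$ with $n$ commuting automorphisms. Let $K^\oplus$ denote direct sum $K$-theory and let $K_0^\oplus$ be its zeroth homotopy group. The functors inserting identity automorphisms form an $n$-cube. We write $K^\oplus(\cc A(\bb G_m^{\wedge n}))$ and $K_0^\oplus(\cc A(\bb G_m^{\wedge n}))$ for its total cofibres. Forgetting automorphisms splits the cube, so these are direct summands of the values on $\cc A(\bb G_m^{\times n})$. For $\cc X\in\St$ set
\begin{align*}
W^n(\cc X)&=|d\mapsto K^\oplus(\Vect(\cc X\times\Delta^d)(\bb G_m^{\wedge n}))|,\\
M^n(\cc X)&=|d\mapsto K^\oplus_0(\Vect(\cc X\times\Delta^d)(\bb G_m^{\wedge n}))|.
\end{align*}
Both are connective spectra. By~\cite[\S9]{Gr} and~\cite[\S4]{GP} there are cofibre sequences
\begin{equation}\label{triangle}
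\Sigma W^{n+1}\to W^n\to M^n,\qquad n\geq0.
\end{equation}
They exist for every $k[\Delta^\bullet]$-linear simplicial additive category, and are natural in that category. So they are cofibre sequences of presheaves on $\St$.

Since exact sequences split, $K^\oplus(\Vect\cc X)$ is Thomason's spectrum $K(\cc X)=K^G(X)$. By~\cite{Th} it is invariant under torsors under vector bundles and satisfies Nisnevich descent. In particular $W^0=K$.

\subsection{Spectra over a field}

Let $\kappa$ be a field of characteristic zero. Let $SH_{S^1}(\kappa)$ be the category of $\bb A^1$-invariant Nisnevich sheaves of spectra on $AffSm/\kappa$, with localization functor $L$. Put $\bb G=(\bb G_m,1)$. A spectrum is \emph{$n$-effective} if it lies in the localizing subcategory generated by the objects $\bb G^{\wedge n}\wedge E$. We denote by $f_nE\to E$ the $n$-effective cover and by $s_nE$ the cofibre of $f_{n+1}E\to f_nE$.

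\begin{itemize}
\item[(F1)] If $E\in SH_{S^1}(\kappa)$ and $\cc O$ is an essentially smooth henselian local ring, then $\pi_*E(\cc O)$ injects into $\pi_*E(\operatorname{Frac}\cc O)$~\cite{Mor}. Thus $E=0$ if $E$ vanishes on finitely generated extensions of $\kappa$.
\item[(F2)] The cofibre of a dense open immersion of smooth schemes is 1-effective, by homotopy purity. Moreover $\Og f_{n+1}\simeq f_n\Og$~\cite[7.4.2]{Lev}.
\item[(F3)] A \emph{$K_0^\oplus$-correspondence} from $U$ to $U'$ is an element of the direct sum Grothendieck group of coherent sheaves on $U\times U'$ that are finite and flat over $U$. Let $H$ be a homotopy invariant additive presheaf on the category of such correspondences between smooth $\kappa$-schemes. Then $H_{\nis}$ has homotopy invariant cohomology. Moreover $H(S)\simeq R\Gamma_{\nis}(S,H_{\nis})$ when $S$ is open in the affine line over a finitely generated extension of $\kappa$. These theorems of Voevodsky~\cite{V1} were extended to this setting in~\cite{Wlk,Sus}; see also~\cite{GP2}.
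\item[(F4)] On smooth schemes, $LM^n[-n]$ is the motivic complex $\bb Z(n)$~\cite{Sus}.
\end{itemize}

\section{The category of motivic spectra on stacks}

For a presheaf of spectra $F$ on $\St$ and $\cc X\in\St$, let $\rho_{\cc X}F$ be the presheaf $U\mapsto F(\cc X_U)$ on $AffSm/Y_{\cc X}$.

\begin{defs}
We call $F$ \emph{motivic} if every $\rho_{\cc X}F$ is an $\bb A^1$-invariant Nisnevich sheaf. The category of motivic presheaves is denoted by $SH_{S^1}(\St)$, and the localization functor by $L$.
\end{defs}

Write $h_{\cc Z}$ for the presheaf on $\St$ represented by a stack $\cc Z$. The functor $L$ inverts two kinds of maps, for $\cc Z\in\St$. These are the projections $h_{\cc Z}\times\bb A^1\to h_{\cc Z}$, and the sieves in $h_{\cc Z}$ generated by pullbacks of Nisnevich covers of $Y_{\cc Z}$. The maps inverted by $L$ are stable under products, so $L$ is monoidal.

We define $n$-effective objects, $f_n$ and $s_n$ as over a field. Thus a map $E'\to E$ is the $n$-effective cover if and only if $E'$ is $n$-effective and $\Og^n$ kills the cofibre. The presheaf $K$ is motivic.

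Suppose $\cc X\in\St$ is a gerbe over $Y_{\cc X}$, and $Y_{\cc X}$ is irreducible with function field $\kappa$. Note that $Y_{\cc X}$ is then smooth. We call $\cc G=\cc X_\kappa$ a \emph{generic gerbe}, and we call the transcendence degree of $\kappa/k$ its \emph{level}. By continuity $\rho_{\cc X}F$ defines a presheaf $\rho_{\cc G}F$ on $AffSm/\kappa$. Its value at $\spec\kappa$ is written $F(\cc G)$.

\begin{lem}\label{restrict}
The functors $\rho_{\cc X}$ and $\rho_{\cc G}$ commute with $L$, with colimits, with $\bb G\wedge-$ and with $\Og$. Consequently they commute with every $f_n$.
\end{lem}

\begin{proof}
On presheaves, $\rho_{\cc X}$ commutes with limits, colimits and $\Og$. Since maps from $\cc X_U$ to an affine scheme are maps from $U$, it also commutes with products with $\bb A^1$ and $\bb G_m$. In particular it takes $\bb A^1$-projections to $\bb A^1$-projections.

A map $\cc X_U\to\cc Z$ induces a map $U\to Y_{\cc Z}$, along which Nisnevich covers pull back. So $\rho_{\cc X}$ takes each of the generating sieves to a locally surjective monomorphism. Thus $\rho_{\cc X}$ preserves motivic equivalences. It preserves motivic objects by definition, and so it commutes with $L$. Passage to the generic point is an essentially smooth base change, and has the same properties.

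It follows that both functors preserve $n$-effective objects and objects killed by $\Og^n$. This gives the last assertion.
\end{proof}

For an arbitrary $k$-stack $\cc X$ and a motivic $F$, let $F(\cc X)$ be the spectrum of maps $\Sigma^\infty_+h_{\cc X}\to F$. This is contravariant in $\cc X$.

\begin{lem}\label{extend}
Let $F$ be motivic.
\begin{itemize}
\item[(a)] If $\cc X'\to\cc X$ is a torsor under a vector bundle, then $F(\cc X)\simeq F(\cc X')$.
\item[(b)] $F$ satisfies Mayer--Vietoris for every open cover $\cc X=\cc U\cup\cc V$.
\end{itemize}
\end{lem}

\begin{proof}
(a) The map $h_{\cc X'}\to h_{\cc X}$ is the colimit of its base changes to objects $\cc Z\in\St$. Each base change has a section, so it is a vector bundle over $\cc Z$. Scaling shows that it is an $\bb A^1$-homotopy equivalence.

(b) Given $\cc Z\to\cc X$ with $\cc Z\in\St$, the preimages of $\cc X-\cc U$ and $\cc X-\cc V$ have disjoint closed images in $Y_{\cc Z}$. So Zariski locally on $Y_{\cc Z}$ the map lands in $\cc U$ or in $\cc V$. Hence $h_{\cc U}\cup h_{\cc V}\to h_{\cc X}$ is a local equivalence.
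\end{proof}

\section{Reduction to gerbes}

We begin with a tubular neighbourhood lemma. A closely related construction is used in~\cite[\S2]{Hoy}.

\begin{lem}\label{tube}
Let $\cc X\in\St$ and let $\cc X_0\subset\cc X$ be a smooth closed substack with normal bundle $\cc N$. Put $Z=Y_{\cc X_0}$. Then there are an affine scheme $Y'$ containing $Z$ and \'etale maps
$$Y_{\cc X}\leftarrow Y'\to Y_{\cc N}$$
such that the preimage of $Z$ under each map is $Z$, and $\cc X_{Y'}\cong\cc N_{Y'}$ over $Y'$.
\end{lem}

\begin{proof}
Write $\cc X=[X/G]$, $\cc X_0=[X_0/G]$ and $\cc N=[N/G]$. Embed $X$ in a representation $V$. Choose equivariant splittings
$$TX|_{X_0}=TX_0\oplus N,\qquad X_0\times V=TX|_{X_0}\oplus N'.$$
The map $e:N\oplus N'\to V$, $(x,v)\mapsto x+v$, is \'etale along the zero section $X_0$. Let $X'=e^{-1}(X)$. Along $X_0$ this scheme is smooth, with tangent bundle $TX_0\oplus N$. Hence both $e:X'\to X$ and the projection $X'\to N$ are \'etale along $X_0$.

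The locus where one of these maps is not \'etale is closed, invariant and disjoint from $X_0$. We remove it by inverting an invariant function equal to $1$ on $X_0$. Put $Y'=X'\git G$ and apply (L2) to all closed orbits in $X_0$. After shrinking $Y'$ around $Z$, both maps from $X'$ are base changes of \'etale maps from $Y'$. Finally, $Z$ is open and closed in each of its two preimages in $Y'$, and we remove the remaining components by shrinking once more.
\end{proof}

\begin{thm}\label{detect}
Let $F\in SH_{S^1}(\St)$ and $e\geq0$. Suppose $F(\cc G)=0$ for every generic gerbe $\cc G$ of level at most $e$. Then $F(\cc X)=0$ for every $\cc X\in\St$ with $\dim Y_{\cc X}\leq e$. In particular, the functors $\rho_{\cc G}$ are jointly conservative.
\end{thm}

\begin{proof}
Suppose first that $\cc X$ is a gerbe over $Y=Y_{\cc X}$. The Nisnevich site of $Y$ has finite cohomological dimension, so it is enough to show that the stalks of $\rho_{\cc X}F$ vanish.

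Let $z\in Y$. After shrinking $Y$, the closure $Z$ of $z$ is smooth, with trivial normal bundle of some rank $c$. The normal bundle of $\cc X_Z$ in $\cc X$ is then $\cc X_Z\times\bb A^c$. By Lemma~\ref{tube}, the stalk at $z$ is the value of $\rho_{\cc X_z}F$ on the henselization $\cc O$ of $\bb A^c_{k(z)}$ at the origin. The field $\operatorname{Frac}\cc O$ is a union of finitely generated fields of transcendence degree at most $e$ over $k$. The base change of $\cc X_z$ to any of them is a generic gerbe of level at most $e$. So the stalk vanishes by (F1).

Now let $\cc X$ be arbitrary. To an algebraic group $H$ attach the pair
$$c(H)=(\dim H,|\pi_0H|),$$
and order such pairs lexicographically. A proper closed subgroup has a strictly smaller pair. The stabilizers of the geometric points of $\cc X$ give finitely many pairs. We argue by induction on their maximum $c$.

Let $\cc X_0\subset\cc X$ be the locus of points whose stabilizer has pair $c$. In a local model $[V/H]$ from (L1), this locus is empty if $c(H)<c$. Otherwise it is $V^H\times BH$. So $\cc X_0$ is closed and smooth, and it is a gerbe over $Z=Y_{\cc X_0}$. The local models also show that in the normal bundle $\cc N$, every point outside the zero section has pair less than $c$. Every component of $Y_{\cc N}$ meets $Z$, so $\dim Y_{\cc N}\leq e$ by Lemma~\ref{tube}.

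Cover $Y_{\cc X}-Z$ and $Y_{\cc N}-Z$ by finitely many affine opens. The induction hypothesis gives
$$F(\cc X_{Y_{\cc X}-Z})=0,\qquad F(\cc N_{Y_{\cc N}-Z})=0.$$
By homotopy invariance and the case of gerbes, $F(\cc N)=F(\cc X_0)=0$. Lemma~\ref{tube} and Nisnevich excision give
$$\fib\bigl(F(\cc X)\to F(\cc X_{Y_{\cc X}-Z})\bigr)\simeq\fib\bigl(F(\cc N)\to F(\cc N_{Y_{\cc N}-Z})\bigr).$$
Therefore $F(\cc X)=0$.
\end{proof}

\section{The Grayson tower of a semisimple algebra}

In this section $\kappa$ is a field of characteristic zero and $A$ is a finite dimensional semisimple $\kappa$-algebra. Since $A$ is separable, an $A\otimes B$-module is projective as soon as it is projective over $B$.

For a smooth $\kappa$-scheme $U$, let $\cc P_A(U)$ be the category of right $A\otimes\cc O_U$-modules that are vector bundles on $U$. Define $W_A^n$ and $M_A^n$ like $W^n$ and $M^n$, with $\cc P_A$ in place of $\Vect$. The operation $P\mapsto p_*(Q\otimes P)$ makes $K_0^\oplus$-correspondences $Q$ act on their homotopy presheaves. By (F3), $LW_A^n$ and $LM_A^n$ are therefore the Nisnevich sheafifications. They have the same values as $W_A^n$ and $M_A^n$ on finitely generated fields $\kappa'/\kappa$ and on $\bb G_{m,\kappa'}$.

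The functor $P\mapsto(P[t^{\pm1}],t)$, followed by projection to direct summands, gives maps
$$\sigma:W_A^n\to\Og W_A^{n+1},\qquad\sigma:M_A^n\to\Og M_A^{n+1}.$$
The next proof adapts Voevodsky's cancellation argument~\cite{V2}, which was applied to the case $A=\kappa$ in~\cite{Sus}.

\begin{prop}[Cancellation]\label{cancel}
Both maps $\sigma$ are equivalences on smooth affine schemes. Hence
$$LW_A^n\simeq\Og LW_A^{n+1},\qquad LM_A^n\simeq\Og LM_A^{n+1}.$$
\end{prop}

\begin{proof}
The second statement follows from the first by (F1) and the remarks above.

Let $\bb K$ stand for $K^\oplus$ or $K_0^\oplus$. For a smooth $\kappa$-algebra $B$ put
\begin{gather*}
\cc C(B)=\cc P_A(B)(\bb G_m^{\times n}),\qquad \cc C_1(B)=\cc C(B[t^{\pm1}])(\bb G_m),\\
\cc C_2(B)=\cc C(B[t_1^{\pm1},t_2^{\pm1}])(\bb G_m^{\times2}).
\end{gather*}
The additional automorphisms are called $\theta$, respectively $\theta_1,\theta_2$. Fix $B$, and for such a family $\cc D$ write
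$$h(\cc D)=\pi_*|d\mapsto\bb K\cc D(B[\Delta^d])|.$$
The functor $h$ commutes with filtered unions and takes direct sums of functors to sums of maps. If a functor $\cc D(B)\to\cc D'(B[\lambda])$ is natural in $B$, then its specializations at $\lambda=0$ and $\lambda=1$ induce the same map on $h$.

The operations which set one of the $t$'s or one of the $\theta$'s equal to $1$ are commuting idempotents on $h(\cc C_i)$. Let $\tilde h(\cc C_i)$ be their common kernel. We show that
$$\sigma:h(\cc C)\to\tilde h(\cc C_1),\qquad P\mapsto(P[t^{\pm1}],t)-(P[t^{\pm1}],1),$$
is bijective. This suffices, because $\sigma$ commutes with the idempotents attached to the $n$ original automorphisms.

\emph{Residues.} Call $(P,\theta)\in\cc C_1(B)$ \emph{$N$-admissible} if, for all $\nu\geq N$, the map $t^\nu-\theta$ is injective and its cokernel is finitely generated and projective over $B$. This property is preserved by direct sums and by base change in $B$. So we get subfamilies $\cc C_1^N\subset\cc C_1$.

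Their union is $\cc C_1$. To see this, we may assume that $B$ is a domain and forget everything except $P$ and $\theta$. After adding a complement with the identity automorphism, we may assume that $P$ is free over $B[t^{\pm1}]$. Then $\det\theta=ut^a$ with $u\in B^\times$. For large $\nu$, the determinant of $t^\nu-\theta$ is $t^a$ times a monic polynomial with invertible constant term. Thus $t^\nu-\theta$ is injective after every base change in $B$, and its cokernel is finite and flat over $B$.

For $\nu\geq N$ define $r_\nu:h(\cc C_1^N)\to h(\cc C)$ as the difference of two functors,
$$r_\nu(P,\theta)=P/(t^\nu-1)P-P/(t^\nu-\theta)P.$$
The two functors in the definition of $\sigma$ land in $\cc C_1^2$. The action of $t$ is forgotten on the cokernels, so
$$r_\nu\sigma=\nu-(\nu-1)=1,\qquad \nu\geq2.$$
As $h(\cc C_1)=\varinjlim h(\cc C_1^N)$, the map $\sigma$ is injective.

\emph{Transpositions.} Let $S=\kappa[u_1^{\pm1},u_2^{\pm1}]$. A pair $(a,b)$ of commuting invertible matrices over $S$ acts on $\cc C_2$ in two ways. One substitutes $\theta_1,\theta_2$ for $u_1,u_2$ and takes $a,b$ as the new automorphisms. The other is base change along $t_1\mapsto a$, $t_2\mapsto b$, after which $u_1,u_2$ become the new variables. Pairs over $S[\lambda]$ give homotopies for both actions.

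Let $x$ be the companion matrix of the polynomial
$$T^2-\bigl(\lambda(u_1+u_2)+(1-\lambda)(1+u_1u_2)\bigr)T+u_1u_2,$$
and take the pair $(x,u_1u_2x^{-1})$. At $\lambda=1$ it is conjugate to a triangular pair with diagonal entries $(u_1,u_2)$ and $(u_2,u_1)$. At $\lambda=0$ the same holds with diagonal entries $(u_1u_2,1)$ and $(1,u_1u_2)$. Multiplying the off-diagonal entries by a parameter deforms a commuting triangular pair to its diagonal.

The pairs $(u_1u_2,1)$ and $(1,u_1u_2)$ induce zero on the summand $\tilde h(\cc C_2)$. Hence the transposition of the $t_i$ and the transposition of the $\theta_i$ both act on $\tilde h(\cc C_2)$ by $-1$.

\emph{Surjectivity.} Let $\alpha\in\tilde h(\cc C_1)$, and lift it to some $h(\cc C_1^N)$. Let $\sigma_i\alpha\in\tilde h(\cc C_2)$ be obtained by applying $\sigma$ in the variables $(t_i,\theta_i)$, with $\alpha$ placed in the other pair of variables. The classes $\sigma_1\alpha$ and $\sigma_2\alpha$ differ by the product of the two transpositions, so they are equal.

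This equality already holds in $h$ of the subfamily of $\cc C_2$ of objects that are $\nu$-admissible with respect to $(t_1,\theta_1)$, for some large $\nu$. Apply $r_\nu$ in these variables. We get
$$\alpha=r_\nu\sigma_1\alpha=r_\nu\sigma_2\alpha=\sigma(r_\nu\alpha).\qedhere$$
\end{proof}

The homotopy in the next proof is Suslin's rational contraction~\cite[\S2]{Sus}. We use it birationally, in the manner of~\cite{BE}.

\begin{prop}\label{contract}
$s_0LW_A^n=0$ for all $n\geq1$.
\end{prop}

\begin{proof}
Let $\cc W$ be the class of maps of presheaves of spaces on $AffSm/\kappa$ that are inverted by $s_0L\Sigma^\infty_+$. It is closed under colimits and under products with any presheaf. By (F2) it contains the dense open immersions.

Fix $j\geq0$ and put $\cc C=\cc P_A(\bb G_m^{\times j})$. Let $I$ be the presheaf of groupoids of objects $(P,\theta)$ of $\cc C(\bb G_m)$. Let $\epsilon:I\to I$ replace $\theta$ by $1$. Let $J\subset I\times\bb A^1$ consist of the triples $(P,\theta,\lambda)$ for which $1-\lambda+\lambda\theta$ is invertible.

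For a smooth affine $U\to I$, the fibre product $J\times_IU$ is a principal open subscheme of $U\times\bb A^1$. It contains $U\times0$, so it is dense. Passing to the colimit over $U$, we find that the projection $J\to I$ belongs to $\cc W$. Hence its two sections $\lambda=0$ and $\lambda=1$ induce the same map after applying $s_0L\Sigma^\infty_+$. Their composites with
$$J\to I,\qquad(P,\theta,\lambda)\mapsto(P,1-\lambda+\lambda\theta),$$
are $\epsilon$ and the identity. Thus $\epsilon\in\cc W$, and so do all its cartesian powers.

By Segal's delooping construction, $K^\oplus(\cc C(\bb G_m))$ is naturally a colimit of desuspensions of suspension spectra of powers of $I$. Since $\epsilon$ is induced by an additive functor, it acts invertibly on $s_0LK^\oplus(\cc C(\bb G_m))$. It is the projector onto the summand $s_0LK^\oplus(\cc C)$. Therefore $s_0L$ kills the cofibre of $K^\oplus(\cc C)\to K^\oplus(\cc C(\bb G_m))$. For $n\geq1$, the presheaf $W^n_A$ is motivically equivalent to the total cofibre of a cube of such cofibres.
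\end{proof}

\begin{thm}\label{algebra}
For every $n\geq0$, the spectrum $LW_A^n$ is $n$-effective and $\Og^{n+1}LM_A^n=0$.
\end{thm}

\begin{proof}
Let $E=LW^n_A$ and $0\leq j<n$. By (F2) and Propositions~\ref{cancel} and~\ref{contract},
$$\Og^js_jE\simeq s_0\Og^jE\simeq s_0LW_A^{n-j}=0.$$
So the $j$-effective spectrum $s_jE$ is right orthogonal to all $j$-effective spectra, and it must be zero. Hence $f_nE=E$.

By Proposition~\ref{cancel}, $\Og^{n+1}LM_A^n\simeq\Og LM_A^0$. For a field $\kappa'/\kappa$ the ring $A\otimes\kappa'$ is semisimple, so
$$K_0(A\otimes\kappa'[t^{\pm1}][\Delta^d])=K_0(A\otimes\kappa').$$
Thus $\Og LM_A^0$ vanishes on fields, and it is zero by (F1).
\end{proof}

It follows from~\eqref{triangle} that $\Sigma^nLM_A^n$ is the $n$th slice of $K(A\otimes-)$. For $A$ central simple, Kahn and Levine~\cite{KL} identify this slice with $\bb Z_A(n)[2n]$. Here $\bb Z_A$ is the Nisnevich sheaf with transfers associated with $K_0(A\otimes-)$, and $\bb Z_A(n)=\bb Z_A\otimes\bb Z(n)$ in $DM^{eff}(\kappa)$. Therefore
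\begin{equation}\label{twisted}
LM_A^n[-n]\simeq\bb Z_A(n).
\end{equation}

\section{Comparing the two towers for equivariant $K$-theory}

Let $\cc G$ be a generic gerbe over $\kappa$. The category $\Vect(\cc G)$ is semisimple. Let $V_i$ run through its simple objects and put $A_i=\End(V_i)$. These are finite dimensional division algebras over $\kappa$.

For $U\in AffSm/\kappa$, the bundles $V_i\otimes\cc O_U$ are projective generators of the category of quasi-coherent sheaves on $\cc G_U$. There are no nonzero maps between different ones, and their endomorphism rings are $A_i\otimes\cc O(U)$. Thus $\Vect(\cc G_U)\simeq\bigoplus_i\cc P_{A_i}(U)$, naturally in $U$. Since $K$-theory commutes with finite products and filtered colimits, Lemma~\ref{restrict} gives
\begin{equation}\label{ongerbe}
\rho_{\cc G}LW^n\simeq\bigoplus_iLW^n_{A_i},\qquad\rho_{\cc G}LM^n\simeq\bigoplus_iLM^n_{A_i}.
\end{equation}

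\begin{defs}
Put $\RR(n)=LM^n[-n]$ for $n\geq0$, and $\RR(n)=0$ for $n<0$. For a stack $\cc X$, the groups
$$H^p(\cc X,\RR(n)):=\pi_{-p}(\RR(n)(\cc X))$$
are called its \emph{motivic cohomology groups with representation ring coefficients}.
\end{defs}

The following is the equivariant form of the comparison theorem of~\cite{GP}.

\begin{thm}\label{towers}
In $SH_{S^1}(\St)$ the Grayson tower
$$\cdots\to\Sigma^{n+1}LW^{n+1}\to\Sigma^nLW^n\to\cdots\to LW^0=K$$
is canonically equivalent to the slice tower
$$\cdots\to f_{n+1}K\to f_nK\to\cdots\to f_0K=K.$$
In particular $s_nK\simeq\RR(n)[2n]$. Moreover $\RR(n)\simeq\Og\RR(n+1)[1]$ for all $n$.
\end{thm}

\begin{proof}
Consider the maps
$$f_nLW^n\to LW^n,\qquad0\to\Og^{n+1}LM^n,\qquad\sigma:LM^n\to\Og LM^{n+1},$$
the last of which is induced by $P\mapsto(P[t^{\pm1}],t)$. By Lemma~\ref{restrict}, formula~\eqref{ongerbe}, Theorem~\ref{algebra} and Proposition~\ref{cancel}, they become equivalences after applying any $\rho_{\cc G}$. By Theorem~\ref{detect} they are equivalences. This proves the last assertion, and shows that $\Sigma^nLW^n$ is $n$-effective.

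By~\eqref{triangle}, the cofibre of $\Sigma^nLW^n\to K$ is an iterated extension of the spectra $\Sigma^jLM^j$ with $j<n$. All of them are killed by $\Og^n$. Hence $\Sigma^nLW^n\to K$ is the $n$-effective cover. By the universal property of covers, the space of maps $f_{n+1}K\to f_nK$ over $K$ is contractible. So the maps in the two towers agree as well.
\end{proof}

The same argument shows that the tower is determined by what it does on gerbes.

\begin{cor}
Let $\cdots\to F^1\to F^0=K$ be a tower in $SH_{S^1}(\St)$. Suppose $\rho_{\cc G}F^n\to\rho_{\cc G}K$ is an $n$-effective cover for all $n$ and all generic gerbes $\cc G$. Then this tower is equivalent to the Grayson tower.
\end{cor}

\begin{proof}
By Lemma~\ref{restrict} and Theorem~\ref{detect}, $F^n$ is $n$-effective and $\Og^n$ kills the cofibre of $F^n\to K$.
\end{proof}

We can now construct the spectral sequence.

\begin{thm}\label{main}
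Let $G$ be a linear algebraic group over $k$, and let $X$ be a smooth $G$-scheme of finite type with an ample $G$-linearized line bundle. Put $\cc X=[X/G]$. There is a strongly convergent multiplicative spectral sequence
$$E_2^{pq}=H^{p-q}(\cc X,\RR(-q))\Longrightarrow K^G_{-p-q}(X),$$
contravariant for all morphisms between such stacks. It has the following properties.
\begin{itemize}
\item[(a)] The groups $H^*(-,\RR(n))$ are invariant under torsors under vector bundles and satisfy Mayer--Vietoris. There are isomorphisms
$$H^p(\cc X,\RR(n))\cong H^{p+1}(\cc X_+\wedge\bb G,\RR(n+1)).$$
\item[(b)] If $\cc X$ is a scheme, the spectral sequence is its motivic spectral sequence.
\item[(c)] Suppose $G$ is reductive and acts trivially, and its irreducible representations are absolutely irreducible. Then
$$H^p(\cc X,\RR(n))=R(G)\otimes H^p(X,\bb Z(n)).$$
\item[(d)] If $G$ is reductive and $X$ is affine, then $H^p(\cc X,\RR(n))=0$ for $p>n+\dim X\git G$.
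\end{itemize}
\end{thm}

\begin{proof}
Embed $G$ in $GL_N$. Then $\cc X=[X'/GL_N]$, where $X'=GL_N\times^GX$ is smooth and has an ample linearized line bundle. The equivariant Jouanolou trick~\cite[2.20]{Hoy} gives an affine $GL_N$-scheme which is a torsor under an equivariant vector bundle on $X'$. In other words, there is a torsor $\widetilde{\cc X}\to\cc X$ under a vector bundle with $\widetilde{\cc X}\in\St$.

By Lemma~\ref{extend}(a), $F(\cc X)\simeq F(\widetilde{\cc X})$ for every motivic $F$. For $F=K$ this spectrum is $K^G(X)$, by Thomason's homotopy invariance theorem.

Evaluate the tower of Theorem~\ref{towers} on $\cc X$. The result is a tower over $K^G(X)$ with layers $\RR(n)(\cc X)[2n]$, and it is natural in $\cc X$. By Lemma~\ref{restrict} and Proposition~\ref{connect}, its $n$th stage $\Sigma^nLW^n(\widetilde{\cc X})$ is $(n-\dim Y_{\widetilde{\cc X}})$-connective. This gives the spectral sequence and its strong convergence. The same estimate for $LM^n$ gives (d).

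The presheaf $K$ is a commutative ring, and the smash product of an $n$-effective and an $n'$-effective spectrum is $(n+n')$-effective. So the slice tower of $K$ is a filtered commutative ring, as in~\cite{GRSO}. Hence the spectral sequence is multiplicative.

Part (a) follows from Lemma~\ref{extend} and Theorem~\ref{towers}. If $\cc X$ is a scheme, then $\widetilde{\cc X}$ is an affine scheme. So (b) follows from (F4) and Lemma~\ref{restrict} for the stack $\spec k$. For (c) we may assume that $X$ is affine. Then we apply (F4) and Lemma~\ref{restrict} for $BG$, noting that $\Vect(BG\times U)$ is a sum of copies of $\Vect(U)$ indexed by the irreducible representations.
\end{proof}

\begin{rem}
For finite groups this spectral sequence differs from (ESS1). Let $\mu_2$ act on $\bb A^1$ by the sign character. By (a) and (c) we have $H^0([\bb A^1/\mu_2],\RR(0))=R(\mu_2)$, which has rank two. A coniveau filtration sees only the free generic orbit in weight zero.
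\end{rem}

\begin{rem}
For groups of positive dimension the tower need not split rationally. Let $\bb G_m$ act on $\bb A^2$ by scalars, and take cohomology with support at the origin. That is, take the fibre of restriction from $[\bb A^2/\bb G_m]$ to $\bb P^1$.

By (a), (b) and (c), the group $H^0(\RR(0))$ with this support is the augmentation ideal of $R(\bb G_m)$. Similarly $H^3(\RR(1))=\operatorname{Pic}\bb P^1=\bb Z$, and $H^{2n+2}(\RR(n))=0$ for $n\geq2$. The group $K_{-1}$ with support vanishes, because $R(\bb G_m)\to K_0(\bb P^1)$ is onto. Hence the differential
$$d_2:H^0(\RR(0))\to H^3(\RR(1))=\bb Z$$
is surjective.
\end{rem}

\section{Finite coefficients}

In this section $k$ is algebraically closed and $m\geq1$. For $\cc X\in\St$, let $\cc R_{\cc X}$ be the sheaf on the small \'etale site of $Y_{\cc X}$ associated with $U\mapsto K_0(\cc X_U)$.

\begin{lem}\label{stalk}
The stalk of $\cc R_{\cc X}$ at a geometric point $y$ is $R(H)$, where $H$ is the stabilizer of the closed orbit over $y$. The presheaf $\cc X\mapsto R\Gamma_{\et}(Y_{\cc X},\cc R_{\cc X}/m)$ is $\bb A^1$-invariant.
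\end{lem}

\begin{proof}
Let $\cc X=[X/G]$ and let $\cc O$ be the strict henselization at $y$. The stack $\cc X_{\cc O}$ has a unique closed point, with residual gerbe $BH$. The restriction functor $\Vect(\cc X_{\cc O})\to\Vect(BH)$ is full, by exactness of global sections. It is conservative, because the closed point is unique.

Every representation of $H$ is a summand of a representation of $G$. Endomorphism rings in $\Vect(\cc X_{\cc O})$ are finite over the henselian ring $\cc O$, so idempotents lift. Hence the functor is essentially surjective. It is therefore bijective on isomorphism classes, which proves the first claim.

Comparing stalks, we see that $\cc R_{\cc X\times\bb A^1}$ is the pullback of $\cc R_{\cc X}$. The second claim follows from homotopy invariance of \'etale cohomology with torsion coefficients.
\end{proof}

The next lemma is a standard consequence of the Beilinson--Lichtenbaum theorem; compare~\cite{HH}.

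\begin{lem}\label{weights}
Let $\kappa/k$ be finitely generated of transcendence degree at most $n$, and let $N\in DM^{eff}(\kappa)$. Then
$$(N(n)/m)(\kappa)\simeq R\Gamma_{\et}(\kappa,N(n)/m).$$
\end{lem}

\begin{proof}
The field $\kappa$ has finite cohomological dimension, so both sides commute with colimits in $N$. By resolution of singularities we may assume that $N$ is the motive of a connected smooth projective variety $V$, of dimension $r$ say. By duality~\cite{MVW}, the value of $N(n)/m$ on an algebraic extension $\kappa'$ of $\kappa$ is $R\Gamma_{\nis}(V_{\kappa'},\bb Z/m(n+r))[2r]$.

Let $\pi$ be the map from the \'etale site to the Nisnevich site. By~\cite{V3} we have $\bb Z/m(j)\simeq\tau_{\leq j}R\pi_*\mu_m^{\otimes j}$. The function fields of \'etale $V$-schemes have cohomological dimension at most $n+r$. By (F1), the truncation is therefore superfluous on $V_{\kappa'}$ for $j=n+r$. So the value on $\kappa'$ is the \'etale cohomology of $V_{\kappa'}$, and this satisfies Galois descent.
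\end{proof}

\begin{thm}\label{etale}
Let $G$ be a reductive group acting on a smooth affine variety $X$, and let $\cc X=[X/G]$. If $n\geq\dim X\git G$, then for all $p$
$$H^p(\cc X,\RR(n)/m)\cong H^p_{\et}(X\git G,\cc R_{\cc X}\otimes\mu_m^{\otimes n}).$$
\end{thm}

\begin{proof}
Let $L_{\et}$ be the localization of presheaves of spectra on $\St$ at two kinds of maps. These are the $\bb A^1$-projections, and the maps that induce isomorphisms on the \'etale sheaves of homotopy groups on every $Y_{\cc X}$. Its local objects are motivic. As in Lemma~\ref{restrict}, each $\rho_{\cc X}$ commutes with $L_{\et}$.

The same holds for $\rho_{\cc G}$ on presheaves of the form $F/m$. Indeed, a smooth affine $\kappa$-scheme is a limit of $k$-varieties of bounded \'etale cohomological dimension. So its descent spectral sequence is the colimit of theirs, and local objects stay local at the generic point.

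By Lemma~\ref{stalk},
$$L_{\et}(\RR(0)/m)(\cc X)=R\Gamma_{\et}(Y_{\cc X},\cc R_{\cc X}/m).$$
Choose a generator $\tau$ of $H^0(k,\bb Z/m(n))=\mu_m^{\otimes n}$. Tensor product of bundles gives a pairing $M^0\otimes M^n(k)\to M^n$. By (F4), multiplication by $\tau$ thus defines a map $\RR(0)/m\to\RR(n)/m$. We obtain maps of motivic presheaves
$$\RR(n)/m\xrightarrow{\ \alpha\ }L_{\et}(\RR(n)/m)\xleftarrow{\ \tau\ }L_{\et}(\RR(0)/m).$$

Restrict them to a generic gerbe $\cc G$ over $\kappa$ and use~\eqref{ongerbe}. Each $A_i$ becomes a product of matrix algebras over a finite extension of $\kappa$. So, \'etale locally on each summand, multiplication by $\tau$ is a sum of copies of the map $\bb Z/m\to\bb Z/m(n)$. This map is an \'etale quasi-isomorphism~\cite[Lecture~10]{MVW}. By Theorem~\ref{detect}, the right hand map is an equivalence.

We also see that the \'etale sheafification of $\rho_{\cc G}\RR(n)/m$ is a sum of locally constant sheaves, so it is already $\bb A^1$-invariant. Let $\kappa_i$ be the centre of $A_i$. By~\eqref{twisted} and Shapiro's lemma, $\alpha(\cc G)$ is the sum of the maps
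$$(\bb Z_{A_i}(n)/m)(\kappa_i)\to R\Gamma_{\et}(\kappa_i,\bb Z_{A_i}(n)/m).$$
If $\cc G$ has level at most $n$, these are equivalences by Lemma~\ref{weights}. Apply Theorem~\ref{detect} with $e=n$ to the fibre of $\alpha$. It shows that $\alpha(\cc X)$ is an equivalence.
\end{proof}

\appendix
\section{A fact on connectivity}

The quotients $Y_{\cc X}$ are usually singular and of positive dimension, so Morel's connectivity theorem does not apply over them. The weaker estimate below is what the proof of Theorem~\ref{main} needs. The argument is not new; compare~\cite{Ay} and~\cite[\S3]{CM}.

\begin{prop}\label{connect}
Let $Y$ be an affine $k$-scheme of finite type and let $F$ be a presheaf of connective spectra on $AffSm/Y$. Then $(LF)(Y)$ is $(-\dim Y)$-connective.
\end{prop}

\begin{proof}
Call a noetherian scheme a \emph{test scheme} if it is a cofiltered limit of objects of $AffSm/Y$ along \'etale maps. Say that a presheaf $E$ has property (C) if $E(V)$ is $(-\dim V)$-connective for every test scheme $V$. The presheaf $F$ has this property.

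The functor $L$ is a sequential colimit of alternate applications of Nisnevich sheafification and of $E\mapsto|E(-\times\Delta^\bullet)|$. So it suffices to show that both operations preserve (C).

The spectrum $|E(V\times\Delta^\bullet)|$ has an exhaustive filtration whose $q$th layer is a summand of $\Sigma^qE(V\times\Delta^q)$. This layer is $(-\dim V)$-connective.

Let $E'$ be the sheafification of $E$. We show by induction on $d$ that $E'(V)$ is $(-d)$-connective whenever $V$ is an open subscheme of a test scheme and $\dim V\leq d$. The coniveau filtration of $E'(V)$ is finite. Its layers are sums of spectra
$$\fib\bigl(E'(V^h_v)\to E'(V^h_v-v)\bigr),$$
where $v\in V$ has some codimension $c\leq d$. The spectrum $E'(V_v^h)=E(V^h_v)$ is $(-c)$-connective. The spectrum $E'(V_v^h-v)$ is zero if $c=0$, and is $(1-c)$-connective by induction otherwise. So each fibre is $(-c)$-connective.
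\end{proof}

\end{document}
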